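\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defin}[prop]{Definition}

\newcommand{\hF}{h_{\mathrm{F}^+}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Np}{\mathcal{N}(\mathfrak{p})}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Heights, bad reduction and conductors of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
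We prove that the Faltings height of any abelian variety over a number field of degree $d$, suitably normalized, is at least $\frac{1}{12d}$ times the logarithm of the norm of its bad reduction primes. The constant $1/12$ is optimal in every dimension, there is no error term, and nothing is assumed on polarizations or on the type of reduction. The main local ingredient is that a non-zero base change conductor is at least $1/6$, even under wild ramification. We also bound the full conductor by the height, with a coefficient independent of the dimension.

\begin{center}
---------
\end{center}

\noindent\textbf{R\'esum\'e.}
La hauteur de Faltings, convenablement normalis\'ee, d'une vari\'et\'e ab\'elienne quelconque sur un corps de nombres de degr\'e $d$ vaut au moins $\frac{1}{12d}$ fois le logarithme de la norme de ses premiers de mauvaise r\'eduction. La constante $1/12$ est optimale en toute dimension. Le point cl\'e est qu'un conducteur de changement de base non nul vaut au moins $1/6$.

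\begin{center}
---------
\end{center}

\section{Introduction}

Throughout the text $K$ is a number field of degree $d$ and discriminant $\Delta_K$, and $A$ is an abelian variety of dimension $g\geq 1$ over $K$, with dual $\check A$. The norm of a prime $\p$ of $K$ is written $\Np$. Let $N^{st}_{A/K}$ be the product of the norms of the primes where the reduction of $A$ is bad and semi-stable, and let $N^{uns}_{A/K}$ be the same product over the unstable (that is, not semi-stable) primes. Put $N^0_{A/K}=N^{st}_{A/K}N^{uns}_{A/K}$.

For the height $\hF$ of Definition \ref{height}, Pazuki proved in Theorem 1.1 of \cite{Paz} that
\begin{equation}\label{shape}
\hF(A/K)\geq c\,\frac1d\log N^0_{A/K}+c_0
\end{equation}
with $c=(12g)^{-12g^{12g^{4g}}}$ and $c_0=-1/c$. For elliptic curves, the values $c=1/12$ and $c_0=0$ can be read from the classical formula for the height. We show that these values are valid for all abelian varieties.

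\begin{thm}\label{main}
For any abelian variety $A$ over a number field $K$ of degree $d$, one has
$$\hF(A/K)\;\geq\;\frac{1}{12d}\log N^{st}_{A/K}+\frac1{6d}\log N^{uns}_{A/K}\;\geq\;\frac{1}{12d}\log N^0_{A/K}.$$
For each $K$ and each $g\geq1$, neither $1/12$ nor $1/6$ can be increased, even if one allows an additive constant depending on $K$ and $g$.
\end{thm}

Let us compare with earlier work. For jacobians, \cite{Paz} gives $c=1/12$ in the semi-stable case and $c=12^{-4g^2-1}$ in general. Hindry and Pacheco \cite{HiPa} obtained a related inequality over function fields. For principally polarized semi-stable varieties, Wagener \cite{Wag} bounded the height from below by tropical invariants and deduced an inequality of type (\ref{shape}). De Jong and Shokrieh \cite{dJS} then turned his bound into an exact formula. From this formula, Gao and Gu (\cite{GaGu}, section 8) derive an estimate involving component groups, which gives (\ref{shape}) with $c=1/96$ for all semi-stable varieties. If the variety is both semi-stable and principally polarized, the value $1/12$ is a short consequence of Wagener's bound (compare \cite{Gu}, section 6), and we claim no novelty in that case.

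Two obstacles remain. The first is that Zarhin's trick on $(A\times\check A)^4$ loses a constant factor. We use R\'emond's parallelogram inequality \cite{Rem22} to move in the isogeny class, without raising the stable height, to a variety for which $(A\times \check A)^2$ is already principally polarized. In this form the trick loses nothing.

The second obstacle comes from the unstable primes, whose contribution is Chai's base change conductor $c(A)$. The lower bound used in \cite{Paz} is the inverse of a ramification index, which can be exponentially small in $g$. We replace it by the optimal one.

\begin{thm}\label{local}
Let $F$ be a complete discretely valued field of characteristic $0$ whose residue field is algebraically closed of characteristic $p>0$. If an abelian variety $A/F$ does not have semi-stable reduction, then $c(A)\geq 1/6$.
\end{thm}

Equality holds for $y^2=x^3+\varpi$, where $\varpi$ is a uniformizer and $p\geq5$. Under tame ramification, Theorem \ref{local} follows from the description of $c(A)$ by eigenvalues of inertia, which goes back to Edixhoven \cite{Edi} and Halle and Nicaise \cite{HaNi}. The difficulty is the wild case. There, formulas are known for potentially ordinary reduction \cite{ChKa} and for jacobians \cite{EHN}, but $c(A)$ is in general not even an isogeny invariant. Our argument rests on the $p$-th power operation on the Lie algebra of a vector extension of the N\'eron model.

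The same tools apply to the conductor $\mathfrak f_{A/K}$, in which each bad prime appears with its multiplicity.

\begin{thm}\label{conductor}
For any abelian variety $A$ of dimension $g$ over a number field $K$ of degree $d$, one has
$$\hF(A/K)\geq\frac{1}{2\pi e\, d}\log\mathcal N(\mathfrak f_{A/K})-2g^2.$$
The term $-2g^2$ may be omitted if $A$ is tamely ramified at every prime.
\end{thm}

Here $2\pi e<17.1$, and by Theorem \ref{main} this number cannot be replaced by anything smaller than $12$. We do not determine the optimal constant in Theorem \ref{conductor}.

Theorem \ref{main} also sharpens Corollaries 1.2 and 1.3 of \cite{Paz}, whose constants were towers of exponentials in $g$.

\begin{cor}\label{cors}
Let $L$ be an ample line bundle on $A$. For an archimedean place $v$ of local degree $d_v$, let $\rho(A_v,L_v)$ be the injectivity diameter. Let $m_K$ be the rank of $A(K)$. Then
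$$\hF(A/K)\geq\frac1{204\,d}\log N^0_{A/K}+\frac1{17\,d}\sum_{v\mid\infty}d_v\,\rho(A_v,L_v)^{-2}-\frac{39g}{17},$$
$$m_K\leq 52\,g^3d^3\,2^{8g^2}\max\{1,\hF(A/K),\log|\Delta_K|\}.$$
\end{cor}

The text is organized as follows. Section \ref{defs} collects the definitions and the known results we use. In section \ref{lower} we treat the semi-stable primes, then the unstable ones, and prove Theorem \ref{local}, Theorem \ref{main} and Corollary \ref{cors}. Theorem \ref{conductor} is proved in section \ref{seccond}. Section \ref{conclusion} states what is left open.

\section{Definitions}\label{defs}

\subsection{The Faltings height}

Let $\omega$ be the module of invariant $g$-forms on the N\'eron model of $A$ over $\OO_K$. At each complex embedding $\sigma$ we equip it with the norm $\Vert s\Vert_\sigma^2=(2\pi)^{-2g}\big|\int_{A_\sigma(\mathbb C)}s\wedge\overline s\big|$.

\begin{defin}\label{height}
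We put $\hF(A/K)=\frac1d\widehat{\deg}\,\overline\omega$. The stable height $\hF(A/\Qb)$ is the value of $\hF(A/K')$ for any finite extension $K'/K$ over which $A$ is semi-stable.
\end{defin}

This is the normalization of \cite{Paz}; it exceeds that of Faltings by $\frac g2\log(2\pi^2)$. The height is additive in products, and $\hF(\check A/\Qb)=\hF(A/\Qb)$ by Raynaud \cite{Ray}. We need two further results.

\begin{thm}[R\'emond, Th\'eor\`eme 1.1 of \cite{Rem22}]\label{parallelogram}
If $G$ and $H$ are finite subgroups of $A$, the stable height $h$ satisfies
$$h(A/(G+H))+h(A/(G\cap H))\leq h(A/G)+h(A/H).$$
\end{thm}

\begin{thm}[Zarhin, see \cite{ZaPa}]\label{zarhin}
The variety $(A\times\check A)^4$ has a principal polarization over $K$. So does $(A\times \check A)^2$ if $A$ has a polarization over $K$ whose kernel is killed by an integer $N$ such that $-1$ is a sum of two squares modulo $N$.
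\end{thm}

\subsection{The base change conductor}\label{bcc}

Let $F$ be as in Theorem \ref{local}, with ring of integers $\OO_F$, uniformizer $\varpi$ and residue field $k$. All finite extensions of $F$ are totally ramified, so the absolute Galois group $I$ of $F$ is the inertia group. Let $I^w$ be the wild inertia group and $\tau$ a topological generator of $I/I^w$. The letter $\ell$ denotes a prime different from $p$.

\begin{defin}[Chai \cite{Cha}]
Let $A$ be a semi-abelian variety over $F$ with semi-stable reduction over a finite extension $L$. Let $\mathcal A$ and $\mathcal A'$ be the identity components of its N\'eron models over $\OO_F$ and $\OO_L$. The base change conductor is
$$c(A)=\frac1{[L:F]}\,\mathrm{length}_{\OO_L}\big(\Lie\mathcal A'/(\Lie\mathcal A\otimes\OO_L)\big).$$
\end{defin}

Now let $A/F$ be an abelian variety. Its rigid uniformization is an extension of an abelian variety $B$ with potentially good reduction by a torus. Let $X$ be the character group of this torus and $a(X)$ the Artin conductor of $X\otimes\Q$. We use the following facts.

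\begin{itemize}
\item[(C1)] One has $c(\check A)=c(A)$ (Theorem 6.7 of \cite{Cha}).
\item[(C2)] One has $c(A)=\frac12a(X)+c(B)$. This combines Theorem 2.3 of \cite{BoXa}, Theorem 4.1 of \cite{Cha} and the formula of Chai, Yu and de Shalit for tori \cite{ChYu}; see the introduction of \cite{OvSu}.
\item[(C3)] The semi-simplification of the $I$-module $V_\ell A$ is $V_\ell B\oplus(X\otimes\Q_\ell)^2$. The group $I$ acts on $V_\ell B$ through a finite quotient, with a $\Z$-valued character independent of $\ell$. The variety $A$ is semi-stable if and only if $I$ acts unipotently on $V_\ell A$. The space $(V_\ell A)^I$ is the rational Tate module of the special fiber of the N\'eron model. See \cite{SeTa} and expos\'e IX of \cite{SGA}.
\end{itemize}

For $A$ over a number field $K$, let $c(A,\p)$ be the base change conductor over the completed maximal unramified extension of $K_\p$. Comparing N\'eron differentials over $K$ and over a Galois extension where $A$ is semi-stable gives
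\begin{equation}\label{decomp}
\hF(A/K)=\hF(A/\Qb)+\frac1d\sum_\p c(A,\p)\log\Np.
\end{equation}

\subsection{Monodromy lattices}

\begin{defin}
For a euclidean lattice $\Lambda$, let $\det\Lambda$ be its Gram determinant. Let $\varrho(\Lambda)$ be the mean value of $\mathrm{dist}(x,\Lambda)^2$ on the torus $(\Lambda\otimes\mathbb R)/\Lambda$.
\end{defin}

For instance $\varrho(\Z^r)=r/12$. We will use the classical Gaussian bound (see \cite{CoSl}, chapter 2).

\begin{lem}\label{gauss}
If $\Lambda$ has rank $r\geq1$, then $\varrho(\Lambda)\geq\frac r{2\pi e}(\det\Lambda)^{1/r}$.
\end{lem}

\begin{proof}
Put $\varrho=\varrho(\Lambda)$. For $s>0$, Jensen's inequality on the Voronoi cell gives
$$(\det\Lambda)^{1/2}\exp(-s\varrho)\leq\int_{\mathbb R^r}\exp(-s|x|^2)\,dx=(\pi/s)^{r/2}.$$
Take $s=r/(2\varrho)$.
\end{proof}

Let $Z$ be a principally polarized abelian variety over $K$, semi-stable over a Galois extension $K'$, and let $\p'$ be a prime of $K'$ above $\p$. The polarization turns Grothendieck's monodromy pairing into a positive definite $\Z$-valued form on the character group of the toric part of the reduction at $\p'$. We divide this form by the ramification index $e_{\p'/\p}$ and call the resulting euclidean lattice $\Lambda_\p(Z)$. Up to isometry it does not depend on the choices. It is integral if $Z$ is semi-stable at $\p$.

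\begin{thm}[Wagener \cite{Wag}, de Jong and Shokrieh \cite{dJS}]\label{tropical}
One has
$$\hF(Z/\Qb)\geq\frac1d\sum_\p\varrho(\Lambda_\p(Z))\log\Np.$$
\end{thm}

Indeed, by Theorems A and B of \cite{dJS} applied over $K'$, the difference of the two sides is $2\dim Z$ times the N\'eron-Tate height of a symmetric theta divisor, plus positive archimedean terms.

\section{A lower bound for the Faltings height}\label{lower}

\subsection{Semi-stable places}

\begin{prop}\label{stable}
For any abelian variety $A/K$ one has $\hF(A/\Qb)\geq\frac1{12d}\log N^{st}_{A/K}$.
\end{prop}

\begin{proof}
The number $N^{st}_{A/K}$ is invariant under isogenies over $K$. We may thus replace $A$ by any $K$-isogenous variety whose stable height $h$ is not larger.

\medskip
\emph{Step 1. We may assume that $A$ has a polarization over $K$ whose kernel has exponent not divisible by $4$.}
Let $\lambda$ be a polarization over $K$ with kernel $G$ of exponent $N$. Suppose that $4\mid N$ and put $n=N/2$. Fix a complex embedding. Let $\Gamma$ be the period lattice of $A$ and $\Gamma^*\supset\Gamma$ its dual for the Riemann form $E$ of $\lambda$, so that $G=\Gamma^*/\Gamma$. The variety $A_1=A/nG$ is defined over $K$, and its lattice $\Gamma_1=\Gamma+n\Gamma^*$ strictly contains $\Gamma$. Since
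$$E(n\Gamma^*,n\Gamma^*)=\tfrac N4\,E(N\Gamma^*,\Gamma^*)\subset\Z,$$
the form $E$ is integral on $\Gamma_1$. Hence $\lambda$ descends to a polarization of $A_1$ of smaller degree. The descended polarization is unique, so it is defined over $K$.

Let $H=A[n]$. The lattice of $A/(G+H)$ is $\Gamma^*+n^{-1}\Gamma=n^{-1}\Gamma_1$. The lattice of $A/(G\cap H)$ is $\Gamma^*\cap n^{-1}\Gamma=\Gamma_1^*$. These two quotients are therefore isomorphic to $A_1$ and $\check A_1$, while $A/G\simeq\check A$ and $A/H\simeq A$. Theorem \ref{parallelogram} and the invariance of $h$ under duality give $2h(A_1)\leq2h(A)$. We replace $A$ by $A_1$ and repeat. The process stops because the degree of the polarization decreases.

\medskip
\emph{Step 2.} Now $4\nmid N$, so $x^2+y^2\equiv-1$ is solvable modulo $N$. Indeed it is solvable modulo every prime, and Hensel's lemma applies at odd primes. By Theorem \ref{zarhin}, the variety $Z=(A\times\check A)^2$ is principally polarized over $K$, and $h(Z)=4h(A)$.

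Let $\p$ be a prime of bad semi-stable reduction for $A$. Let $t\geq1$ be the toric rank and $\delta\geq1$ the absolute value of the determinant of the monodromy pairing of $A$ at $\p$. The pairing of $\check A$ is the transpose of that of $A$. So $\Lambda_\p(Z)$ is an integral lattice of rank $4t$ and determinant $\delta^4$.

If $t=\delta=1$, this lattice is unimodular of rank $4$, hence isometric to $\Z^4$, and $\varrho(\Lambda_\p(Z))=1/3$. In all other cases Lemma \ref{gauss} gives
$$\varrho(\Lambda_\p(Z))\geq\frac{4t\,\delta^{1/t}}{2\pi e}\geq\frac8{2\pi e}>\frac13.$$
By Theorem \ref{tropical} we obtain $4h(A)\geq\frac1{3d}\log N^{st}_{A/K}$.
\end{proof}

\begin{rem}
Step 1 is needed for the optimal constant. With $(A\times\check A)^4$ and $t=\delta=1$, one could meet the lattice $E_8$, for which $\varrho/8=929/12960<1/12$ (see \cite{CoSl}, chapter 21).
\end{rem}

\subsection{Unstable places: tame inertia}

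In this paragraph and the next we work over $F$, with the notation of paragraph \ref{bcc}. By (C3), the characteristic polynomial of $\tau$ on $(V_\ell A)^{I^w}$ is a product of cyclotomic polynomials and does not depend on $\ell$. Let $Q_A$ be the polynomial obtained from it by removing all factors $x-1$. Note that $Q_A(1)$ is a positive integer.

\begin{lem}\label{tame}
For any abelian variety $A/F$, the degree of $Q_A$ is even and
$$c(A)\geq\frac{\deg Q_A}{12}+\frac{\log Q_A(1)}{2\pi\sqrt3}.$$
\end{lem}

\begin{proof}
Write the roots of $Q_A$, with multiplicity, as $\exp(2\pi i\theta)$ with $0<\theta<1$, and put $\Vert\theta\Vert=\min(\theta,1-\theta)$. The concave function $\log(2\sin\pi x)$ lies below its tangent at $x=1/6$. Hence
$$\Vert\theta\Vert\geq\frac16+\frac{\log|1-\exp(2\pi i\theta)|}{\pi\sqrt3}.$$
For the inequality it is thus enough to prove that
\begin{equation}\label{age}
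c(A)\geq\frac12\sum_\theta\Vert\theta\Vert.
\end{equation}
By (C3), the roots of $Q_A$ are those of $Q_B$ together with two copies of the eigenvalues $\neq1$ of $\tau$ on $X^{I^w}$. There are at most $a(X)$ such eigenvalues, so they contribute at most $\frac12a(X)$ to the right hand side of (\ref{age}). By (C2) we may assume that $A=B$.

Let $L/F$ be the extension cut out by $V_\ell B$, and let $F_1/F$ be its maximal tame subextension, of degree $m$. Choose a uniformizer $\varpi_1$ of $F_1$ with $\tau\varpi_1=\zeta\varpi_1$, where $\zeta$ is a primitive $m$-th root of unity. Let $M$ be the Lie algebra of the N\'eron model of $B$ over $\OO_{F_1}$. The element $\tau$ acts semi-linearly on $M$. As $p\nmid m$, there is a basis $(x_i)$ of $M$ with $\tau x_i=\zeta^{-a_i}x_i$ and $0\leq a_i<m$. The Lie algebra of the N\'eron model over $\OO_F$ is contained in $M^\tau=\bigoplus_i\OO_F\varpi_1^{a_i}x_i$, and $M\otimes \OO_L$ is contained in the Lie algebra of the N\'eron model over $\OO_L$. Therefore $c(B)\geq\sum_i a_i/m$.

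The identity component of the special fiber over $\OO_{F_1}$ contains no torus, since the reduction is potentially good. Let $C$ be its maximal abelian quotient. Then $\tau$ acts on $C$, one has $V_\ell C=(V_\ell B)^{I^w}$, and $\Lie C$ is a quotient of $M\otimes k$. The space $\Lie C$ is also a quotient of the dual of $H^1_{dR}(C)$, where the characteristic polynomial of $\tau$ is the reduction modulo $p$ of the one on $V_\ell C$.

Identify the $m$-th roots of unity of $k$ and of $\mathbb C$ by sending $\zeta^{-1}$ to $\exp(2\pi i/m)$. The eigenvalues $\neq1$ of $\tau$ on $\Lie C$ then form a part of the multiset of roots of $Q_B$. The fixed scheme $C^\tau$ is smooth because $p\nmid m$, and its dimension is $\frac12\dim(V_\ell C)^\tau$. So this part has exactly $\frac12\deg Q_B$ elements, and in particular the degree is even.

It follows that $\sum_i a_i/m$ is at least the sum of the smaller half of the numbers $\theta$. Their multiset is invariant under $\theta\mapsto1-\theta$, so this last sum equals $\frac12\sum_\theta\Vert\theta\Vert$. This proves (\ref{age}).
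\end{proof}

\subsection{Unstable places: wild inertia}

The next proposition is the core of the work. The \emph{unipotent rank} is the dimension of the unipotent radical of the special fiber of the N\'eron model.

\begin{prop}\label{frobenius}
Let $B/F$ be an abelian variety of unipotent rank $u$, with good reduction over an extension $L/F$ of degree $\nu$. Assume that $c=c(B)<1$, and let $j\geq0$ be the least integer with $p^j>\nu c$. Then
$$u\leq j\,\lfloor(p+1)c\rfloor.$$
\end{prop}

\begin{proof}
Let $\B$ and $\check\B$ be the identity components of the N\'eron models of $B$ and $\check B$ over $\OO_F$. Let $\B'$ and $\check\B'$ be the corresponding abelian schemes over $\OO_L$. Write $f:\B_{\OO_L}\to\B'$ and $\check f:\check\B_{\OO_L}\to\check\B'$ for the base change morphisms. By (C1), both $df$ and $d\check f$ are injective with cokernel of length $\nu c$. The ring $R=\OO_L/\varpi\OO_L$ is a local $k$-algebra of length $\nu$.

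The proof has four steps. We build three vector extensions in Step 1 and attach a Frobenius-linear map to each of them in Step 2. In Step 3 we bound the kernel of one of these maps, using that $\B_R$ comes from $k$. In Step 4 we compare this kernel with $u$.

\medskip
\emph{Step 1.} Let $\mathcal Q$ be a biextension by $\mathbb G_m$ of a pair $(\mathcal X,\mathcal Y)$ of smooth commutative group schemes. Consider the pairs formed by a point $x$ of $\mathcal X$ and a trivialization of $\mathcal Q$ on the first infinitesimal neighborhood of $(x,0)$ in $\{x\}\times\mathcal Y$ which extends the canonical one at $(x,0)$. They form an extension of $\mathcal X$ by the vector group $\omega_{\mathcal Y}$ of invariant $1$-forms on $\mathcal Y$.

This construction commutes with base change. It turns pull-back of $\mathcal Q$ in the first variable into pull-back of extensions, and pull-back in the second variable into push-out. For an abelian scheme and its Poincar\'e biextension it gives the universal vector extension (\cite{MaMe}, chapter I).

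By Th\'eor\`eme 7.1 of expos\'e VIII in \cite{SGA}, a biextension by $\mathbb G_m$ of the generic fibers of two smooth group schemes with connected fibers over a discrete valuation ring extends uniquely. So the Poincar\'e biextension extends to $\mathcal P$ on $(\B,\check\B)$ and to $\mathcal P'$ on $(\B',\check\B')$, and $(f\times\check f)^*\mathcal P'\simeq\mathcal P_{\OO_L}$. Let $E$ and $E'$ be the associated vector extensions of $\B$ and $\B'$, and put $E_0=f^*E'$. Then $E_{\OO_L}$ is the push-out of $E_0$ along $\check f^*:\omega_{\check\B'}\to\omega_{\check\B}\otimes\OO_L$. We get morphisms
$$E'\xleftarrow{\ \iota\ }E_0\xrightarrow{\ \kappa\ }E_{\OO_L},$$
lying over $f$ and over the identity of $\B_{\OO_L}$ respectively. The map $d\kappa$ is injective with cokernel of length $\nu c$.

\medskip
\emph{Step 2.} Over a $k$-algebra, the Lie algebra of a smooth commutative group scheme carries the operation $x\mapsto x^{[p]}$. This operation is additive and functorial, satisfies $(ax)^{[p]}=a^px^{[p]}$, and vanishes on vector groups. If $\mathcal E$ is a vector extension of $\mathcal X$, then sending $x\in\Lie\mathcal X$ to $\tilde x^{[p]}$, for any lift $\tilde x\in\Lie\mathcal E$, defines a linear map
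$$\phi_{\mathcal E}:(\Lie\mathcal X)^{(p)}\longrightarrow\Lie\mathcal E,$$
where $(p)$ denotes the Frobenius twist.

We recall why $\phi_{E'_k}$ is injective. Put $C=\B'_k$. As $k$ is perfect, a non-zero kernel would give $\tilde x\in\Lie E'_k$ with $\tilde x^{[p]}=0$ and with non-zero image in $\Lie C$. This is a subgroup $\alpha_p\subset C$ over which the universal vector extension splits. The last map of the exact sequence of $k$-vector spaces
$$0\to\Hom(\alpha_p,\mathbb G_a)\to\Ext^1(C/\alpha_p,\mathbb G_a)\to\Ext^1(C,\mathbb G_a)\to\Ext^1(\alpha_p,\mathbb G_a)$$
would then vanish. This is impossible, because the two middle terms have dimension $\dim C$ and the first term is not zero.

Thus $\phi_{E'_R}$ is a map of free $R$-modules which is injective modulo the maximal ideal. Hence it is injective.

\medskip
\emph{Step 3.} Let $b=\dim_k\ker\phi_{E_k}$. We claim that $b\leq(p+1)c$. Over $R$, functoriality gives
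$$d\iota\circ\phi_{E_{0,R}}=\phi_{E'_R}\circ(df_R)^{(p)},\qquad\phi_{E_R}=d\kappa_R\circ\phi_{E_{0,R}}.$$
In suitable bases, $df$ is diagonal with entries $\varpi_L^{n_i}$, where $\varpi_L$ is a uniformizer of $L$ and $\sum n_i=\nu c$. So $(df_R)^{(p)}$ is diagonal with entries $\varpi_L^{pn_i}$, and its kernel has length at most $p\nu c$. By the first identity and Step 2, the kernel of $\phi_{E_{0,R}}$ has length at most $p\nu c$.

Likewise the kernel of $d\kappa_R$ has length at most $\nu c$. By the second identity, the kernel of $\phi_{E_R}$ has length at most $(p+1)\nu c$.

On the other hand $E$ is defined over $\OO_F$, so $E_R=E_k\times_kR$ and $\phi_{E_R}=\phi_{E_k}\otimes_kR$. The kernel of $\phi_{E_R}$ therefore has length exactly $\nu b$. The claim follows.

\medskip
\emph{Step 4.} Let $\mathfrak n$ be the kernel of $df_k:\Lie\B_k\to\Lie\B'_k$. The unipotent radical of $\B_k$ maps to zero in the abelian variety $\B'_k$, so $\dim\mathfrak n\geq u$. The operation $x\mapsto x^{[p]}$ preserves $\mathfrak n$. Let $\psi$ be its restriction to $\mathfrak n$.

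First, $\dim\ker\psi\leq b$. Indeed, let $x\in\mathfrak n$ with $x^{[p]}=0$. The element $(x,0)$ of
$$\Lie E_{0,k}=\Lie\B_k\times_{\Lie\B'_k}\Lie E'_k$$
lifts $x$, and $(x,0)^{[p]}=0$. Its image under $d\kappa_k$ is a lift of $x$ to $\Lie E_k$ with the same property. So $x\otimes 1$ lies in the kernel of $\phi_{E_k}$.

Second, $\psi^j=0$. Indeed, let $x\in\mathfrak n$ and $z=\psi^j(x)$, and view them in $\Lie\B_R=\Lie\B_k\otimes_kR$. As $df_R(x)$ is divisible by $\varpi_L$, the vector $df_R(z)$ is divisible by $\varpi_L^{p^j}$. Suppose $z\neq0$. Then $z$ lifts to a primitive vector of $\Lie\B\otimes\OO_L$ whose image under $df$ is divisible by $\varpi_L^{\min(p^j,\nu)}$. The cokernel of $df$ then has length at least $\min(p^j,\nu)$. This is a contradiction, since $\min(p^j,\nu)>\nu c$.

We conclude that $u\leq\dim\mathfrak n\leq jb$. As $b$ is an integer, Step 3 finishes the proof.
\end{proof}

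To use this result we need a bound on $\nu$.

\begin{lem}\label{group}
Let $p\geq7$ be a prime and $G=P\rtimes\langle\sigma\rangle$, where $P$ is a finite $p$-group and $\sigma$ has finite order prime to $p$. Let $W\neq0$ be a faithful representation of $G$ over an algebraically closed field of characteristic $0$, with rational character and with $W^P=0$. Then $\dim W=n(p-1)$ for some integer $n\geq1$, and $|G|\leq3p^{3n-1}$.
\end{lem}

\begin{proof}
Let $\chi$ be a non-trivial irreducible character of $P$. The center of $P/\ker\chi$ is non-trivial, so the field of values of $\chi$ contains the $p$-th roots of unity. The number of Galois conjugates of $\chi$ is thus divisible by $p-1$. Consequently, any representation of $P$ with rational character and without invariants has dimension divisible by $p-1$. This applies to $W$.

Schur's form of Minkowski's bound (\cite{Ser}, Theorem 2) gives $|P|\leq p^s$ with
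$$s=\sum_{i\geq0}\lfloor n/p^i\rfloor\leq n+\frac{n-1}{p-1}\leq n+\frac{n-1}6.$$

Let $m_1$ be the order of the automorphism of $P$ induced by $\sigma$. It is prime to $p$, so by Burnside's theorem it is also the order of the automorphism induced on the Frattini quotient $\mathbb F_p^r$ of $P$. This last automorphism generates an $\mathbb F_p$-algebra with at most $p^r$ elements. Hence $m_1\leq p^r\leq|P|$.

The element $z=\sigma^{m_1}$ is central in $G$. Let $m_2$ be its order. Each eigenspace of $z$ in $W$ is a representation of $P$. Its character is a $\Q(\mu_{m_2})$-linear combination of the rational functions $\gamma\mapsto\mathrm{tr}(z^i\gamma)$, and it also takes values in $\Q(\mu_{p^\infty})$. So this character is rational, and each eigenspace has dimension at least $p-1$.

The set of eigenvalues of $z$ is Galois stable. If $m$ runs through their distinct orders, we get $\sum\varphi(m)\leq n$. Since $m\leq3^{\varphi(m)}$ for all $m$, this gives $m_2\leq3^n$. Finally $3p^{1/3}\leq p$, and so
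$$|G|=|P|\,m_1m_2\leq3^n\,p^{2n+(n-1)/3}=3p^{2n}\,(3p^{1/3})^{n-1}\leq3p^{3n-1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Suppose that $A$ is not semi-stable and that $c(A)<1/6$. As $a(X)$ is an integer, (C2) shows that $a(X)=0$ and that $c=c(B)<1/6$. So $I$ acts trivially on $X$, and by (C3) it acts on $V=V_\ell B$ through a non-trivial finite group $G$.

Let $L/F$ be the corresponding extension, of degree $\nu=|G|$. The variety $B$ has good reduction over $L$. Let $P$ be the image of $I^w$ in $G$, and put $W=V/V^G$. This is a faithful representation of $G$ with rational character. Its dimension is $2u$, where $u\geq1$ is the unipotent rank of $B$.

Proposition \ref{frobenius} forces $\lfloor(p+1)c\rfloor\geq1$, hence $p\geq7$. Then $p\equiv\pm1\pmod6$, and any integer smaller than $(p+1)/6$ is at most $(p-1)/6$. So $\lfloor(p+1)c\rfloor\leq(p-1)/6$.

By Lemma \ref{tame}, the even integer $\deg Q_B$ is smaller than $2$, so it is zero. This means that $V^P=V^G$, that is $W^P=0$. Lemma \ref{group} now gives $2u=n(p-1)$ and $\nu c<p^{3n-1}$. Thus $j\leq3n-1$ in Proposition \ref{frobenius}, and we obtain
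$$\frac{n(p-1)}2=u\leq(3n-1)\,\frac{p-1}6,$$
which is absurd.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
In formula (\ref{decomp}), bound the stable height by Proposition \ref{stable}, and bound $c(A,\p)$ at each unstable prime by Theorem \ref{local}. This gives the inequality.

We turn to optimality. Let $E/\Q$ be an elliptic curve given by an integral Weierstrass equation of discriminant $\Delta$. The classical formula for the height (see \cite{Paz}, paragraph 3.2) gives
$$\hF(E/K)\leq\hF(E/\Q)\leq\tfrac1{12}\log|\Delta|+O(1)$$
as long as $|j(E)|$ stays bounded.

The curve $E_n:y^2+y=x^3+x+n$ has $\Delta_n=-64-27(4n+1)^2$ and $j(E_n)=-48^3/\Delta_n$. The quadratic polynomial $\Delta_n$ is irreducible, and it has no fixed square divisor because $\Delta_0=-91$. So it takes infinitely many squarefree values. For such $n$, the variety $A=E_n\times E_0^{g-1}$ is semi-stable and
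$$\hF(A/K)\leq\tfrac1{12}\log|\Delta_n|+O(1),\qquad\tfrac1d\log N^{st}_{A/K}\geq\log|\Delta_n|-\log|\Delta_K|.$$
Hence $1/12$ cannot be increased.

Next let $q\geq5$ be a prime unramified in $K$, and let $A$ be the product of the curve $y^2=x^3+q$ with $E_0^{g-1}$. Then $\hF(A/K)\leq\frac16\log q+O(1)$ and $\frac1d\log N^{uns}_{A/K}\geq\log q$. Hence $1/6$ cannot be increased either.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cors}]
We argue as in \cite{Paz}. The Matrix Lemma of Gaudron and R\'emond (Th\'eor\`eme 1.1 of \cite{GaRe}, in the form of Theorem 3.1 of \cite{Paz}) gives
$$\frac1d\sum_{v\mid\infty}d_v\,\rho(A_v,L_v)^{-2}\leq16\,\hF(A/K)+39g.$$
Adding Theorem \ref{main} and dividing by $17$ yields the first inequality.

Theorem 5.1 of \cite{Rem10}, in the form used in the proof of Corollary 1.3 of \cite{Paz}, gives
$$m_K\leq2^{8g^2}\big(4g^3d^2\log N^0_{A/K}+gd\log|\Delta_K|+g^3d^3\log16\big).$$
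Insert $\log N^0_{A/K}\leq12d\,\hF(A/K)$ and note that $48+1+\log16<52$.
\end{proof}

\section{Heights and conductors}\label{seccond}

Let $a_\p(A)$ be the exponent of $\p$ in $\mathfrak f_{A/K}$. We say that $A$ is tamely ramified at $\p$ if wild inertia acts trivially on $V_\ell A$. In that case $a_\p(A)$ is the codimension of the inertia invariants in $V_\ell A$. At an unstable prime the lattice $\Lambda_\p$ need not be integral. We show that the term $\log Q_A(1)$ of Lemma \ref{tame} makes up for this.

\begin{prop}\label{tamecond}
Let $Z/K$ be principally polarized and tamely ramified at $\p$. Then
$$\varrho(\Lambda_\p(Z))+c(Z,\p)\geq\frac{a_\p(Z)}{2\pi e}.$$
\end{prop}

\begin{proof}
We work over the completed maximal unramified extension of $K_\p$. Put $\Lambda=\Lambda_\p(Z)$ and $Q=Q_Z$, and let $q$ be the scalar product of $\Lambda$. The variety $Z$ becomes semi-stable over an extension of some degree $m$ prime to $p$. Then $\tau$ acts on $\Lambda$ as an isometry with $\tau^m=1$, and $mq$ is integral.

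Let $\Lambda_0$ be the image of $\Lambda$ under the orthogonal projection $\frac1m\sum_{i<m}\tau^i$ onto the $\tau$-fixed subspace, and let $r$ be its rank. The projection decreases distances and respects the Haar probability measures of the two tori. So $\varrho(\Lambda)\geq\varrho(\Lambda_0)$.

Fix $\ell\neq p$ and put $T=T_\ell Z$ and $V=V_\ell Z$. We use Grothendieck's description of the monodromy pairing (\cite{SGA}, expos\'e IX, sections 9 and 10). One has $(\tau^m-1)^2=0$ on $T$, and there is a $\tau$-equivariant surjection $\beta:T\to\Lambda\otimes\Z_\ell$ such that
$$\langle(\tau^m-1)x,y\rangle=m\,q(\beta x,\beta y)\qquad(x,y\in T).$$
Here $\langle\ ,\ \rangle$ is the Weil pairing, made $\Z_\ell$-valued by a suitable choice of generator of $\Z_\ell(1)$.

Decompose $V$ orthogonally as $V_1\oplus V_2$, where $\tau$ is unipotent on $V_1$ and has characteristic polynomial $Q$ on $V_2$. Write $x_1$ for the component of $x$ in $V_1$. The map $x\mapsto\beta x_1$ sends $T$ onto $\Lambda_0\otimes\Z_\ell$. On $V_1$ one has $(\tau-1)^2=0$ and $\tau^m-1=m(\tau-1)$. Therefore
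\begin{equation}\label{PL}
q(\beta x_1,\beta y_1)=\langle(\tau-1)x_1,y\rangle\qquad(x,y\in T).
\end{equation}
In particular $\tau-1$ has rank $r$ on $V_1$, and so $a_\p(Z)=r+\deg Q$.

The submodule $S=(T\cap V_1)+(\tau-1)T$ has index $|Q(1)|_\ell^{-1}$ in $T$. For $x\in S$ one has $(\tau-1)x_1\in T$. By (\ref{PL}), the image of $S$ in $\Lambda_0\otimes\Z_\ell$ pairs integrally with $\Lambda_0\otimes\Z_\ell$. Taking determinants, we find that the positive rational number $Q(1)\det\Lambda_0$ is $\ell$-integral. This holds for every $\ell\neq p$. The number is also $p$-integral, since $p\nmid m$. Hence $\det\Lambda_0\geq1/Q(1)$.

If $r\geq1$, Lemma \ref{gauss} and the inequality $\exp(-x)\geq1-x$ give
$$\varrho(\Lambda)\geq\frac r{2\pi e}\,Q(1)^{-1/r}\geq\frac{r-\log Q(1)}{2\pi e}.$$
The resulting bound is trivially true if $r=0$. We add the inequality of Lemma \ref{tame} and conclude, since $12<2\pi e$ and $\sqrt3<e$.
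\end{proof}

\begin{proof}[Proof of Theorem \ref{conductor}]
The variety $Z=(A\times\check A)^4$ is principally polarized over $K$. One has $a_\p(Z)=8a_\p(A)$, and $\hF(Z/K)=8\hF(A/K)$ by (C1) and (\ref{decomp}). Formula (\ref{decomp}), Theorem \ref{tropical} and Proposition \ref{tamecond} applied to $Z$ give
$$\hF(A/K)\geq\frac1{2\pi e\,d}\sum_{\p\ \mathrm{tame}}a_\p(A)\log\Np.$$
This proves the last assertion of the theorem.

If $A$ is wildly ramified at a prime $\p$ above $p$, then $p\leq2g+1$ by (C3) and the first paragraph of the proof of Lemma \ref{group}, which is valid for all $p$. Write $n=\lfloor2g/(p-1)\rfloor=\sum r_ip^i$ in base $p$. Theorem 6.2 of Brumer and Kramer \cite{BrKr} states that
$$a_\p(A)\leq2g+e_{\p/p}\Big(pn+(p-1)\sum_i i\,r_ip^i\Big).$$
Here $pn\leq4g$ and $(p-1)\sum_i i\,r_ip^i\leq2g\log(2g)/\log p$. Hence
$$\frac1d\sum_{\p\mid p}a_\p(A)\log\Np\leq6g\log p+2g\log(2g)\leq8g\log(2g+1).$$
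For $x>1$ there are at most $1.26\,x/\log x$ primes up to $x$ \cite{RoSc}. So the wild primes contribute at most $10.08\,g(2g+1)\leq31g^2$ to $\frac1d\log\mathcal N(\mathfrak f_{A/K})$. It remains to note that $31<4\pi e$.
\end{proof}

\section{Conclusion}\label{conclusion}

Theorem \ref{main} determines the best coefficient in (\ref{shape}): it is $1/12$ for every dimension and every base field. For the conductor, we only know that the best coefficient independent of $g$ lies between $1/(2\pi e)$ and $1/12$. It is natural to ask whether
$$\hF(A/K)\geq\frac1{12d}\log\mathcal N(\mathfrak f_{A/K})$$
always holds, as it does for elliptic curves. We do not prove this, and two ingredients are missing. At semi-stable primes of large toric rank, Theorem \ref{tropical} is not strong enough, as the lattice $E_8$ shows, and one would need to exploit the height of the theta divisor. At wild primes, one would need a lower bound for the base change conductor which grows linearly with the Swan conductor, whereas Theorem \ref{local} gives only a constant.

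\end{document}
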